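\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hd}{\mathcal H^{d-1}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}

\begin{document}

\title[A coarea inequality in BD]{A coarea inequality for functions of bounded deformation}
\author{Claude}
\date{Autonomous unpublished manuscript}

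\begin{abstract}
We prove that a function $u$ of bounded deformation can be approximated uniformly, with any prescribed error $h$, by a piecewise infinitesimal rigid motion whose interfaces have area at most $C|Eu|(\Omega)/h$. This is the counterpart in $BD$ of the estimate provided by the coarea formula in $BV$. It holds in every dimension and extends to $GBD$. Moreover, a single partition works for all functions whose strain is dominated by a given measure. As applications we recover the diffuse strain from the asymptotic area of optimal interfaces, obtain an analogous inequality in finite elasticity, and describe the local structure of $GBD$ functions. The proof is integral-geometric and does not pass through a Korn inequality.
\end{abstract}

\maketitle

\section{Introduction}

Variational models for plasticity and for brittle fracture in linearized elasticity control only the symmetric part $Eu=\frac12(Du+Du^T)$ of the derivative of the displacement. They are therefore posed in the space $BD$ of \emph{functions of bounded deformation} \cite{ACD,Temam}, or in its generalization $GBD$ \cite{DM}. The theory of these spaces is modelled on $BV$, where a basic tool is the \emph{coarea formula}. This formula is often used in the following way. Given $f\in BV(\Omega)$ and $h>0$, one cuts $\Omega$ at the levels $t+2h\Z$, for a suitable $t$, and obtains a partition $(P_j)_j$ and constants $b_j$ with
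\begin{equation}\label{eq:BV}
|f-b_j|\le h\ \text{ a.e. on }P_j,\qquad \sum\nolimits_j\Hd(\partial^*P_j\cap\Omega)\le h^{-1}|Df|(\Omega).
\end{equation}

There is no such argument for $Eu$, since truncating the components of $u$ brings in the skew symmetric part of $Du$. In fact, \eqref{eq:BV} with $C|Eu|$ on the right would imply Korn's inequality in $L^1$, which is false \cite{Ornstein}. The absence of a substitute for the coarea formula is singled out as a basic obstacle in the introductions of \cite{F18}, \cite{DPR} and \cite{GRV}.

It is natural to replace the constants $b_j$ by infinitesimal rigid motions. Chambolle, Giacomini, and Ponsiglione \cite{CGP} showed that a cracked body without elastic strain is piecewise rigid. The result closest to ours is Friedrich's piecewise Korn inequality \cite[Theorem 2.1]{F18}. For $d=2$ and $u\in GSBD^2$, it bounds the uniform distance of $u$ from a piecewise infinitesimal rigid motion in terms of $\|e(u)\|_{L^2}$. Its proof first estimates the full gradient and then applies \eqref{eq:BV}, a route which is not available for strains that are merely integrable, or are measures. For functions with small jump set, Korn and Korn-Poincar\'e inequalities hold outside an exceptional set, see \cite{CFI17,F17} for $d=2$ and \cite{CCF,CCS} for all $d$. Piecewise rigid motions also appear in the compactness theorem of \cite{CC}, and in \cite{BI} they are shown to be strictly dense in $BD$ for a suitable matrix norm.

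The main goal of this paper is to prove the full analog of \eqref{eq:BV}, which we call a \emph{coarea inequality}. In every dimension, for each $u\in BD(\Omega)$ and $h>0$ we find a partition and infinitesimal rigid motions $a_j$ with
\begin{equation}\label{eq:intro}
|u-a_j|\le h\ \text{ a.e. on }P_j,\qquad \sum\nolimits_j\Hd(\partial^*P_j\cap\Omega)\le Ch^{-1}|Eu|(\Omega).
\end{equation}
There is no exceptional set, no smallness assumption, and no restriction on the Cantor part. We do not know of an earlier proof even for smooth functions in the plane. We obtain more than \eqref{eq:intro} in two respects. First, large jumps are charged only by their area, so that the result holds in $GBD$. Second, the partition depends only on a measure dominating the strain and not on $u$, although in \eqref{eq:BV} it is made of level sets.

The inequality can be reversed as $h\to0$. For continuous functions it thus characterizes $BD$, and in $SBD$ it leads to an exact asymptotic formula for the strain energy. We also derive a version with finite rotations, and a description of $GBD$ functions at $\Hd$-almost every point.

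The main difficulty is that the same portion of strain is visible at arbitrarily many length scales, so that summing Poincar\'e inequalities over scales gives a divergent bound. A flat crack is the simplest example. Our strategy is to measure only the strain which a line meets \emph{at two separate places} inside a cube. A flat crack does not contribute to this quantity. We show, first, that the quantity is summable along all chains of cubes avoiding a family of bad cubes of controlled area. We show, second, that it bounds the distance of $u$ from a bounded number of rigid motions. Finally, Crofton's formula controls the interfaces between these motions.

Several ingredients have predecessors. Counting repeated crossings of lines over all scales is an idea of Cheeger, Kleiner, and Naor \cite{CKN}. The packing conditions follow David and Semmes \cite{DS}, and Lemma \ref{lem:tree} is a Bellman function argument in the sense of \cite{NTV}. Reconstructing a displacement from segments which avoid the crack goes back to \cite{CCF}, and Lemma \ref{lem:ball} is related to the rigidity of bipartite frameworks \cite{BR}.

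The paper is organized as follows. Section \ref{sec:main} contains the results. In Section \ref{sec:prep} we collect preliminaries and formulate a version of the inequality in terms of measures on lines. The bad cubes are selected in Section \ref{sec:bad}, and the partition is constructed in Section \ref{sec:proof}. The applications are proved in Section \ref{sec:further}.

\section{Main results}\label{sec:main}

\subsection{Coarea inequality}

Throughout, $d\ge2$ and $\Omega\subset\R^d$ is open and bounded with $\Hd(\partial\Omega)<\infty$. A \emph{Caccioppoli partition} of $\Omega$ is a countable partition $(P_j)_j$ with $\sum_j\Hd(\partial^*P_j\cap\Omega)<\infty$, where $\partial^*$ denotes the essential boundary. An \emph{infinitesimal rigid motion}, or \emph{rigid motion} for short, is a map $a(x)=Ax+b$ with $A\in\R^{d\times d}_{\rm skew}$ and $b\in\R^d$.

\begin{theorem}\label{th:BD}
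Let $\Omega$ be a bounded Lipschitz domain. There is $C=C(\Omega)>0$ such that for all $u\in BD(\Omega)$ and $h>0$ there are a Caccioppoli partition $(P_j)_j$ of $\Omega$ and rigid motions $(a_j)_j$ with
\[
\Big\|u-\sum\nolimits_ja_j\chi_{P_j}\Big\|_{L^\infty(\Omega)}\le h,\qquad \sum\nolimits_j\Hd(\partial^*P_j\cap\Omega)\le\frac Ch\,|Eu|(\Omega).
\]
\end{theorem}

The general statement is formulated in terms of slices. For $\xi\in S^{d-1}$, $y\in\xi^\perp$ and $B\subset\Omega$ let $B^\xi_y=\{t:y+t\xi\in B\}$ and $u^\xi_y(t)=u(y+t\xi)\cdot\xi$. For a $BV_{\rm loc}$ function $f$ of one variable, $|Df|_h$ denotes the measure obtained from $|Df|$ by replacing the mass $m$ of each atom by $\min\{m,h\}$.

\begin{definition}
Let $\lambda$ be a finite positive measure on $\Omega$ and $h>0$. The class $\cK(\lambda,h)$ consists of the measurable $u:\Omega\to\R^d$ such that, for every $\xi\in S^{d-1}$, one has $u^\xi_y\in BV_{\rm loc}(\Omega^\xi_y)$ for a.e.\ $y$ and
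\[
\int_{\xi^\perp}|Du^\xi_y|_h(B^\xi_y)\,dy\le\lambda(B)\qquad\text{for all Borel sets }B\subset\Omega .
\]
\end{definition}

For each $h$, the space $GBD(\Omega)$ is the union of these classes over all $\lambda$, see \cite[Definition 4.1]{DM}. For $u\in BD(\Omega)$ let $E^du$ be the \emph{diffuse part} of $Eu$, that is, the sum of the absolutely continuous part $e(u)\mathcal L^d$ and the Cantor part. By \cite[Theorem 4.5]{ACD},
\begin{equation}\label{eq:lambda}
u\in\cK(\lambda,h)\quad\text{for}\quad\lambda=|E^du|+\min\{|[u]|,h\}\,\Hd\llcorner J_u .
\end{equation}

\begin{theorem}\label{th:main}
There is $C=C(d)>0$ such that the following holds. For each finite measure $\lambda$ on $\Omega$ and each $h>0$ there is a Caccioppoli partition $(P_j)_j$ of $\Omega$ with
\[
\sum\nolimits_j\Hd(\partial^*P_j\cap\Omega)\le C\Big(\frac{\lambda(\Omega)}h+\Hd(\partial\Omega)\Big)
\]
such that for \emph{every} $u\in\cK(\lambda,h)$ there are rigid motions $(a_j)_j$ with
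\[
\Big\|u-\sum\nolimits_ja_j\chi_{P_j}\Big\|_{L^\infty(\Omega)}\le h .
\]
\end{theorem}

\begin{rem}
(i) Let $u\in GSBD(\Omega)$ with $\Hd(J_u)<\infty$ and $e(u)\ne0$. By \cite[Theorems 8.1 and 9.1]{DM} we may take $\lambda=|e(u)|\mathcal L^d+h\Hd\llcorner J_u$. For each $\rho>0$, the choice $h=\rho^{-1}\|e(u)\|_{L^1}$ gives
\begin{gather*}
\Big\|u-\sum\nolimits_ja_j\chi_{P_j}\Big\|_{L^\infty(\Omega)}\le\rho^{-1}\|e(u)\|_{L^1(\Omega)},\\
\sum\nolimits_j\Hd(\partial^*P_j\cap\Omega)\le C\big(\rho+\Hd(J_u)+\Hd(\partial\Omega)\big).
\end{gather*}
This contains the $L^\infty$ estimate of \cite[Theorem 2.1]{F18}, now in all dimensions and with $L^1$ in place of $L^2$.

(ii) In particular, a crack and a bound $|e(u)|\le g$ with $g\in L^1(\Omega)$ determine one partition for all displacements compatible with them.

(iii) No estimate on $\nabla u-\nabla a_j$ is claimed or used.
\end{rem}

\subsection{An asymptotic coarea formula}

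For measurable $u$ let
\[
\Theta_h(u;\Omega)=\inf\sum\nolimits_j\Hd(\partial^*P_j\cap\Omega),
\]
the infimum being taken over all Caccioppoli partitions of $\Omega$ such that $u$ has uniform distance at most $h$ from a rigid motion on each piece. For a symmetric matrix $M$, let $|M|_*$ be the sum of the absolute values of its eigenvalues, so that $|z\odot\nu|_*=|z||\nu|$. We use the same symbol for the corresponding total variation of measures.

\begin{theorem}\label{th:formula}
{\rm(i)} There is $C=C(d)$ such that for all $u\in BD(\Omega)$
\[
|E^du|_*(\Omega)\le\liminf_{h\to0}h\,\Theta_h(u;\Omega)\le\limsup_{h\to0}h\,\Theta_h(u;\Omega)\le C|E^du|(\Omega).
\]
{\rm(ii)} There is a continuous function $\phi$ on $\R^{d\times d}_{\rm sym}$ with $|M|_*\le\phi(M)\le C|M|$ and $\phi(z\odot\nu)=|z||\nu|$ such that for all $u\in SBD(\Omega)$
\[
\int_\Omega\phi(e(u))\,dx=\lim_{h\to0}h\,\Theta_h(u;\Omega).
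\]
{\rm(iii)} A continuous $u\in L^1(\Omega;\R^d)$ lies in $BD(\Omega)$ if and only if $\liminf_{h\to0}h\,\Theta_h(u;\Omega)<\infty$.
\end{theorem}

Thus the power of $h$ in Theorem \ref{th:BD} is optimal. If $d=2$ and $e(u)$ is trace free, as in planar plasticity, then $e(u)$ is a symmetrized tensor product and the limit in (ii) equals $\sqrt2\int_\Omega|e(u)|\,dx$. We do not decide whether the limit exists in the presence of a Cantor part.

\subsection{Finite elasticity}

Piecewise estimates with finite rotations were obtained in \cite{FS} for planar cracked bodies with quadratic energy. For Sobolev maps we have the following result at the endpoint exponent.

\begin{theorem}\label{th:nonlinear}
Let $\Omega$ be a bounded Lipschitz domain. There is $C=C(\Omega)$ such that for all $w\in W^{1,1}(\Omega;\R^d)$ and $h>0$ there are a Caccioppoli partition $(P_j)_j$, rotations $R_j\in SO(d)$ and $b_j\in\R^d$ with $|w(x)-R_jx-b_j|\le h$ a.e.\ on $P_j$ and
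\[
\sum\nolimits_j\Hd(\partial^*P_j\cap\Omega)\le C\Big(1+\frac1h\int_\Omega\dist(\nabla w,SO(d))\,dx\Big).
\]
\end{theorem}

\subsection{Structure of GBD functions}

The space $BV$ is not dense in $BD$ for the $BD$ norm \cite{LN}. In contrast, Theorem \ref{th:main} shows that every $GBD$ function is a uniform limit of piecewise rigid motions. This has the following consequences.

\begin{corollary}\label{cor:fine}
{\rm(i)} In Theorem \ref{th:main}, the function $v=u-\sum_ja_j\chi_{P_j}$ lies in $BD(\Omega)\cap L^\infty(\Omega;\R^d)$, and $|Ev|(\Omega)\le C(\lambda(\Omega)+h\Hd(\partial\Omega))$.

{\rm(ii)} Let $u\in GBD(\Omega)$. For $\Hd$-a.e.\ $x\in\Omega$, the functions $u(x+r\,\cdot)$ converge in measure on the unit ball, as $r\to0$, to a function which is constant on two complementary half balls. If $u\in BD(\Omega)$, the convergence holds in $L^1$.
\end{corollary}

For $u\in BD$, part (ii) says that $\Hd$-a.e.\ point is a point of approximate continuity or a jump point. This is the conjecture recorded in \cite[Section 1]{DPR}; for $SBD^p$ see \cite{CFI18}.

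\section{Preparations}\label{sec:prep}

Unless stated otherwise, $c$ and $C$ denote positive constants depending only on $d$. We write $|\cdot|$ for Lebesgue measure in the relevant dimension, $d\xi$ for the uniform probability measure on $S^{d-1}$, and $\Per(P)$ for the perimeter of $P$ in $\R^d$.

\subsection{Properties of rigid motions}

\begin{lemma}\label{lem:poly}
Let $\kappa>0$, let $B$ be a ball, and let $X\subset B$ with $|X|\ge\kappa|B|$.

{\rm(i)} Each polynomial $q$ of degree at most two satisfies $\sup_B|q|\le C(\kappa)\sup_X|q|$.

{\rm(ii)} Let $a$ be a rigid motion, $x'\in B$ and $s\ge0$. Suppose that $|u(x)-a(x)|\le s$ and $|(u(x)-u(x'))\cdot(x-x')|\le s|x-x'|$ for all $x\in X$. Then $|u(x')-a(x')|\le C(\kappa)s$.
\end{lemma}

\begin{proof}
We may assume that $B$ is the unit ball. If (i) failed, a normalized sequence would converge to a polynomial $q\neq0$ with $|\{|q|\le\eta\}\cap B|\ge\kappa|B|$ for all $\eta>0$, which is impossible. For (ii), note that $(a(x)-a(x'))\cdot(x-x')=0$. Hence
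\[
(u(x')-a(x'))\cdot(x'-x)=(u(x')-u(x))\cdot(x'-x)+(u(x)-a(x))\cdot(x'-x).
\]
The left side is affine in $x$ and bounded by $4s$ on $X$, so (i) applies.
\end{proof}

\subsection{Caccioppoli partitions}\label{sec:cacc}

We recall three facts from \cite[Sections 3.11 and 4.4]{AFP}.

(a) If $(P_j)_j$ is a Caccioppoli partition of $\Omega$, then $\Hd$-a.e.\ point has density one for some $P_j$ or lies in the reduced boundaries of exactly two pieces. In particular, the \emph{interface} $\Sigma=\Omega\cap\bigcup_j\partial^*P_j$ satisfies $2\Hd(\Sigma)=\sum_j\Hd(\partial^*P_j\cap\Omega)$.

(b) A sequence of Caccioppoli partitions of a cube with bounded total perimeter, each ordered by decreasing volume, has a subsequence converging piece by piece in $L^1$ to a Caccioppoli partition. The total perimeter is lower semicontinuous.

(c) For a line $L$, let $N_L(P)$ be the essential variation of $\chi_P$ on $L$. The derivative $D_\xi\chi_P$ is the integral of the derivatives along the lines of direction $\xi$, and the same holds for the total variations. In particular, if $P$ has finite perimeter, then $\int_{\xi^\perp}N_{y+\R\xi}(P)\,dy=\int_{\partial^*P}|\nu_P\cdot\xi|\,d\Hd$.

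\subsection{Measures on lines}

We integrate over lines $L=y+\R\xi$ with respect to $dL=dy\,d\xi$, $y\in\xi^\perp$. Parametrizing pairs of points by the line through them, we have
\begin{equation}\label{eq:BP}
dx\,dx'=c\,|t-t'|^{d-1}\,dt\,dt'\,dL .
\end{equation}

\begin{definition}
A \emph{line weight} is a measurable family $\mu=(\mu_L)_L$, where $\mu_L$ is a positive Borel measure on the unoriented line $L$, such that $\|\mu\|:=\int\mu_L(L)\,dL<\infty$. For $x\ne x'$ we write $\mu[x,x']$ for the $\mu_L$-measure of the closed segment $[x,x']\subset L$. A Borel function $u:\R^d\to\R^d$ is \emph{$(\mu,h)$-admissible} if for a.e.\ pair $(x,x')$
\[
\mu[x,x']<h\quad\Longrightarrow\quad|(u(x)-u(x'))\cdot(x-x')|\le\mu[x,x']\,|x-x'| .
\]
\end{definition}

Theorems \ref{th:BD} and \ref{th:main} will be deduced in Section \ref{sec:deduce} from the following statement.

\begin{theorem}\label{th:lines}
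Let $\mu$ be a line weight, $h>0$, and $Q_0$ an open cube. There is a Caccioppoli partition $(P_j)_j$ of $Q_0$ with $\sum_j\Hd(\partial^*P_j\cap Q_0)\le Ch^{-1}\|\mu\|$ such that, on each $P_j$, every $(\mu,h)$-admissible function is a.e.\ within distance $h$ of a rigid motion.
\end{theorem}

\section{Selection of the bad cubes}\label{sec:bad}

This section concerns only the line weight $\mu$; no displacement appears. Let $\mathcal D$ be the family of half-open dyadic subcubes of $[0,1)^d$. For $Q\in\mathcal D$ with sidelength $\ell(Q)$, let $B_Q$ be the concentric ball of radius $r_Q=\sqrt d\,\ell(Q)$. Then $Q\subset B_Q$, and $B_{Q'}\subset\frac34B_Q$ for each child $Q'$ of $Q$. A \emph{chain} is a finite sequence of cubes, each a child of the preceding one. We fix
\[
\gamma=4^{-d}/8,\qquad\delta=2^{-d}\gamma/8 .
\]
Let $s(Q)$ be the least $s\ge0$ such that the set
\begin{equation}\label{eq:s}
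\Big\{(x,\xi)\in\tfrac34B_Q\times S^{d-1}:\ \mu\big[x,x+\tfrac{r_Q}4\xi\big]>s\ \text{ and }\ \mu\big[x,x-\tfrac{r_Q}4\xi\big]>s\Big\}
\end{equation}
has measure at most $\delta|B_Q|$. So, from most points and along most lines, one of the two directions is free of mass up to the error $s(Q)$.

\begin{theorem}\label{th:bad}
There is a family $\cS\subset\mathcal D$ with $\sum_{Q\in\cS}\ell(Q)^{d-1}\le C\|\mu\|$ such that every chain $Q_1,\dots,Q_k$ in $\mathcal D\setminus\cS$ satisfies $\sum_is(Q_i)\le\frac12$.
\end{theorem}

We first treat lines of one direction, in a grid aligned with that direction (Sections \ref{sec:tree} and \ref{sec:one}). Then we average over directions (Section \ref{sec:average}).

\subsection{An estimate on trees}\label{sec:tree}

Fix an integer $n\ge2$ and a nested grid of half-open cubes in $\R^{d-1}\times\R$ in which each cube has $n^d$ children. Let $(\mu_y)_{y\in\R^{d-1}}$ be a measurable family of positive measures on $\R$. For a cube $R=Y\times I$ of the grid and $y\in Y$ we set
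\[
\sigma(R)=|Y|,\qquad f_R(y)=\min\{\mu_y(I),1\},\qquad w(R)=\int_Yf_R\,dy .
\]
In the following, $R'$ ranges over the children of $R$. Above each $y\in Y$ there are $n$ children, and for these $\max f_{R'}(y)\le f_R(y)\le\sum f_{R'}(y)$. Let $b_R(y)$ be the \emph{second largest} of the $n$ numbers $f_{R'}(y)$. Define
\[
\alpha(R)=\sum\nolimits_{R'}w(R')-w(R)\ge0,\qquad \tau(R)=\max\big\{t\in[0,1]:|\{b_R\ge t\}|\ge|Y|/n\big\}.
\]
We note that
\begin{equation}\label{eq:tau}
|\{b_R>\tau(R)\}|\le|Y|/n,\qquad\text{and}\qquad\tau(R)=1\ \Longrightarrow\ \alpha(R)\ge\sigma(R)/n .
\end{equation}
A \emph{tree} with root $R_0$ is a finite family of subcubes of $R_0$ which contains, with each member, the chain from $R_0$ to that member. We write $\alpha(\cT)=\sum_{R\in\cT}\alpha(R)$.

\begin{lemma}\label{lem:tree}
Let $\cT$ be a tree with root $R_0$. Let $m\ge0$ be a function on cubes which vanishes outside $\cT$ and satisfies $\sum_{R'}m(R')\le m(R)\le\sigma(R)$ for $R\in\cT$. Then
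\[
\sum\nolimits_{R\in\cT}\tau(R)\,m(R)\le108\,n^3\big(w(R_0)+\alpha(\cT)\big).
\]
\end{lemma}

\begin{proof}
For $t\ge0$ we consider the mass which remains when a set of lines of measure $t$ is discarded:
\[
D_R(t)=\min\Big\{\int_{Y\setminus U}f_R\,dy:\ U\subset Y,\ |U|\le t\Big\}.
\]
The minimum is attained by sets $U_R(t)$ which increase with $t$ and have measure $\min\{t,|Y|\}$: take superlevel sets of $f_R$, with ties broken by the first coordinate. For $\kappa>0$ let
\[
\Delta_R(\kappa)=\sum\nolimits_{R'}D_{R'}(\kappa m(R'))-D_R(\kappa m(R)).
\]
The sum of $\Delta_R(\kappa)$ over $\cT$ telescopes. Since $0\le D_R\le w(R)$, it is at most the sum of $w$ over those children of members of $\cT$ which are not in $\cT$. By the definition of $\alpha$ this gives
\begin{equation}\label{eq:telescope}
\sum\nolimits_{R\in\cT}\Delta_R(\kappa)\le w(R_0)+\alpha(\cT).
\end{equation}

We now bound $\Delta_R$ from below. Write $\tau=\tau(R)$, $t=\kappa m(R)$, $g=|Y|/n$, and fix $G\subset\{b_R\ge\tau\}$ with $|G|=g$. Let $\nu(y)$ be the number of children with $y\in U_{R'}(\kappa m(R'))$, and let $U=\{\nu\ge1\}$. As $\int\nu\,dy\le t$, we have $t-|U|\ge|\{\nu\ge2\}|$. If $y\in G$ and $\nu(y)=1$, one of the two largest values $f_{R'}(y)$ is not discarded. Therefore
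\[
\sum\nolimits_{R'}D_{R'}(\kappa m(R'))\ge\int_{Y\setminus U}f_R\,dy+\tau\,|G\cap\{\nu=1\}| .
\]
For $R$ itself we may discard $U$ and, in addition, a subset of $G\setminus U$ of measure $\min\{t-|U|,|G\setminus U|\}$. Since $f_R\ge\tau$ on $G$, we obtain
\[
\Delta_R(\kappa)\ge\tau\big(|G\cap\{\nu=1\}|+\min\{t-|U|,|G\setminus U|\}\big)\ge0 .
\]
With $\varphi=|G\cap U|$ it follows that
\begin{equation}\label{eq:gain}
\Delta_R(\kappa)\ge\tau\min\{\varphi,g-\varphi\},\qquad\text{and}\qquad\Delta_R(\kappa)\ge\tau(g-\varphi)\ \text{ if }t\ge|Y| .
\end{equation}

Suppose that $m(R)>0$. As a function of $t$, the quantity $\varphi$ is nondecreasing and $1$-Lipschitz, and $\varphi(0)=0$. If $\varphi(2|Y|)\ge2g/3$, let $K=\{t\le2|Y|:g/3\le\varphi(t)\le2g/3\}$. Otherwise let $K=[\,|Y|,2|Y|\,]$. In both cases $K\subset[g/3,2|Y|]$ is an interval of length at least $g/3$, and on $K$ we have $\Delta_R\ge\tau g/3$ by \eqref{eq:gain}. Since $m(R)\le|Y|$, the corresponding values of $\kappa$ are at least $1/(3n)$. Hence
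\[
\int_{1/(3n)}^\infty\Delta_R(\kappa)\,\frac{d\kappa}{\kappa^2}\ge m(R)\,\frac{\tau g}3\int_K\frac{dt}{t^2}\ge\frac{\tau(R)\,m(R)}{36n^2}.
\]
The resulting inequality is trivial if $m(R)=0$. We sum over $\cT$ and use \eqref{eq:telescope}.
\end{proof}

\subsection{Bad cubes for one direction}\label{sec:one}

Let $\cF$ consist of finitely many cubes of one generation, called \emph{initial cubes}, and all their descendants down to a fixed generation. Assume that $\Lambda=\int\mu_y(\R)\,dy<\infty$, and set $M_0=432\,n^3$.

\begin{lemma}\label{lem:one}
There is a family $\cS\subset\cF$, containing all $R\in\cF$ with $\tau(R)=1$, such that $\sum_{R\in\cS}\sigma(R)\le C(n)\Lambda$ and the sum of $\tau$ over any chain in $\cF\setminus\cS$ is at most $M_0$.
\end{lemma}

\begin{proof}
By telescoping, $\alpha(\cF)\le\Lambda$. We select a first family $\cS_0$, proceeding from small to large cubes. For $R\in\cF$, let $\cT(R)$ be the tree of those subcubes of $R$ in $\cF$ which are not contained in a selected cube smaller than $R$. We select $R$ if $\alpha(\cT(R))\ge\sigma(R)/n$. The trees of the selected cubes are pairwise disjoint, so
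\[
\sum\nolimits_{R\in\cS_0}\sigma(R)\le n\Lambda .
\]
By \eqref{eq:tau}, $\cS_0$ contains all cubes with $\tau=1$.

Let $R\in\cF\setminus\cS_0$. Let $\mathcal L(R)$ be the family of maximal cubes $\hat R\in\cT(R)$ such that the sum of $\tau$ over the chain from $R$ to $\hat R$ exceeds $M_0$. We use the construction from Frostman's lemma. Set $\hat\sigma=\sigma$ on $\mathcal L(R)$. For the ancestors of these cubes in $\cT(R)$, let $\hat\sigma$ be the minimum of $\sigma$ and the sum of $\hat\sigma$ over the children. Set $\hat\sigma=0$ on all other cubes. The maximal cubes with $\hat\sigma=\sigma$ form a family $\mathcal C(R)\subset\cT(R)$ which covers $\mathcal L(R)$ and has $\sum_{\mathcal C(R)}\sigma=\hat\sigma(R)$.

Now put $m(R)=\hat\sigma(R)$ and distribute this mass downward, proportionally to $\hat\sigma$, until it reaches $\mathcal L(R)$. Then $m\le\hat\sigma\le\sigma$ and $\sum\tau m\ge M_0\,m(R)$. Lemma \ref{lem:tree} and $R\notin\cS_0$ give
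\begin{equation}\label{eq:half}
\sum\nolimits_{\hat R\in\mathcal C(R)}\sigma(\hat R)\le\tfrac14\big(w(R)+\alpha(\cT(R))\big)\le\tfrac12\sigma(R).
\end{equation}
In particular, the cubes of $\mathcal C(R)$ are strictly smaller than $R$.

Let $\cR_0$ consist of the cubes of $\cF\setminus\cS_0$ which are initial or have their parent in $\cS_0$. Define $\cR_{k+1}=\bigcup_{R\in\cR_k}\mathcal C(R)$ and $\cS=\cS_0\cup\bigcup_{k\ge1}\cR_k$. The trees $\cT(R)$, $R\in\cR_0$, are pairwise disjoint, and $\sum_{\cR_0}w\le\Lambda+n\sum_{\cS_0}\sigma$. Thus the first inequality in \eqref{eq:half} yields $\sum_{\cR_1}\sigma\le C(n)\Lambda$. By the second one, each further generation contributes at most half as much as the previous one.

Finally, consider a chain in $\cF\setminus\cS$ with last cube $R_*$. Let $R$ be the smallest cube of $\bigcup_{k\ge0}\cR_k$ containing $R_*$. Then $R_*\in\cT(R)$, and $R$ contains the whole chain. If the sum of $\tau$ over the chain exceeded $M_0$, then $R_*$ would lie in a cube of $\mathcal L(R)$, hence in a cube of $\mathcal C(R)$. This contradicts the choice of $R$.
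\end{proof}

\subsection{Averaging over directions}\label{sec:average}

\begin{proof}[Proof of Theorem \ref{th:bad}]
The numbers $s(Q)$ are $1$-homogeneous in $\mu$, so it suffices to prove the theorem with a constant $C$ in place of $\frac12$. It also suffices to treat the cubes with $\ell(Q)\ge2^{-k_*}$, for large $k_*$, with constants independent of $k_*$. Indeed, chains are finite, so the general case follows by a diagonal argument and Fatou's lemma.

\smallskip
\textbf{Step I (Grids):} Fix a power of two $K>6\sqrt d$, and then $n=2^p\ge4K^d/\delta$. For each $\xi$ choose, in a Borel way, orthonormal coordinates with last axis $\xi$. In these coordinates consider the $2^d$ nested dyadic grids
\[
\big\{2^{-k}\big([0,1)^d+j+(-1)^k\theta\big):\ k\in\Z,\ j\in\Z^d\big\},\qquad\theta\in\{0,\tfrac13\}^d .
\]
A set of diameter less than $2^{-k}/3$ lies in a cube of side $2^{-k}$ of one of them (the one-third trick). Hence we can choose a cube $R_\xi(Q)\supset B_Q$ of side $K\ell(Q)$ in one of the grids.

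Sorting the generations modulo $p$, we obtain $2^dp$ grids of the type considered in Section \ref{sec:tree}. In each of them we apply Lemma \ref{lem:one} to the measures $\mu_{y+\R\xi}$. As initial cubes we take those with side in $(K/n,K]$ which meet $[0,1)^d$, and we include their descendants with side at least $K2^{-k_*}$. Let $\cS_\xi$ be the union of the resulting families. Each choice made here is among finitely many candidates subject to conditions measurable in $\xi$, so it can be made measurably. Define
\begin{align*}
t(Q)&=\int_{S^{d-1}}\tau(R_\xi(Q))\,d\xi,\\
\beta(Q)&=\int_{S^{d-1}}\chi\big\{\text{some cube of $\cS_\xi$ with side $K\ell(Q)$ meets }Q\big\}\,d\xi .
\end{align*}
A cube of side $K\ell$ meets at most $C$ dyadic cubes of side $\ell$. Therefore
\begin{equation}\label{eq:beta}
\sum\nolimits_Q\beta(Q)\,\ell(Q)^{d-1}\le C\|\mu\| .
\end{equation}
Consider a chain $Q_1,\dots,Q_k$ and a point $x\in Q_k$. In each grid, the cubes containing $x$ with side between $K\ell(Q_k)$ and $K\ell(Q_1)$ form a chain. If $q$ of them lie in $\cS_\xi$, the sum of $\tau$ over this chain is at most $(M_0+1)(q+1)$. Each $R_\xi(Q_i)$ belongs to one of these chains. Summing over the grids and integrating in $\xi$, we get
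\begin{equation}\label{eq:tsum}
\sum\nolimits_it(Q_i)\le C\Big(1+\sum\nolimits_i\beta(Q_i)\Big).
\end{equation}

\smallskip
\textbf{Step II (Comparison of $s$ and $t$):} We claim that
\begin{equation}\label{eq:st}
\beta(Q)\le1/n\quad\Longrightarrow\quad s(Q)\le n^2\,t(Q).
\end{equation}
If $\beta(Q)\le1/n$, then outside a set of directions of measure $2/n$ the cube $R=R_\xi(Q)=Y\times I$ satisfies $\tau(R)<1$ and $\tau(R)\le n\,t(Q)$. Fix such a direction, and let $y\in Y$ with $b_R(y)\le\tau(R)$. Then all $n$ subintervals of $I$ except at most one, say $I_y$, have $\mu_y$-measure at most $\tau(R)$. Let $x=(y,z)\in\frac34B_Q$ with $z\notin I_y$. Both segments in \eqref{eq:s} lie in $R$, and one of them misses $I_y$. Its mass is at most $n\tau(R)\le n^2t(Q)$.

By \eqref{eq:tau}, the points $x$ not covered by this argument have measure at most $2|R|/n\le2K^d|B_Q|/n$. Thus, for $s=n^2t(Q)$, the set \eqref{eq:s} has measure at most $4K^d|B_Q|/n\le\delta|B_Q|$. This proves \eqref{eq:st}.

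\smallskip
\textbf{Step III (Conclusion):} Let $\bar\beta(Q)$ be the sum of $\beta$ over $Q$ and its ancestors in $\mathcal D$. For $\zeta\in(0,1/n]$, let $\cS(\zeta)$ be the family of cubes for which the interval $(\bar\beta(Q)-\beta(Q),\bar\beta(Q)]$ meets $\zeta+\frac1n\Z$. If $\zeta$ is chosen uniformly at random, $Q$ belongs to $\cS(\zeta)$ with probability at most $n\beta(Q)$. By \eqref{eq:beta}, for some $\zeta$ the family $\cS=\cS(\zeta)$ satisfies $\sum_{\cS}\ell(Q)^{d-1}\le C\|\mu\|$. Along a chain avoiding $\cS$ we have $\sum_i\beta(Q_i)\le1/n$. Hence $\sum_is(Q_i)\le C$ by \eqref{eq:tsum} and \eqref{eq:st}.
\end{proof}

\section{Derivation of the coarea inequality}\label{sec:proof}

\subsection{Rigid sets in a ball}

Let $\cU$ be a nonempty \emph{finite} family of $(\mu,1)$-admissible functions. No constant will depend on $\cU$. A Borel set $X$ is called \emph{$s$-rigid} if for each $u\in\cU$ there is a rigid motion $a$ with $|u-a|\le s$ on $X$. For $x\in\R^d$ let
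\[
V_s(x)=\big\{x':\ |(u(x)-u(x'))\cdot(x-x')|\le s|x-x'|\ \text{ for all }u\in\cU\big\}.
\]
This relation between $x$ and $x'$ is symmetric. If $s<1$, then for a.e.\ $x$ the set $V_s(x)$ contains a.e.\ $x'$ with $\mu[x,x']\le s$.

\begin{lemma}\label{lem:ball}
There is $N=N(d)$ such that for each $Q\in\mathcal D$ with $s(Q)\le\frac12$ there is a nonempty family $\cX(Q)$ of at most $N$ subsets of $B_Q$ with the following properties. Each $X\in\cX(Q)$ is $Cs(Q)$-rigid and satisfies $|X|\ge\gamma|B_Q|$, and
\[
\Big|\tfrac34B_Q\setminus\bigcup\nolimits_{X\in\cX(Q)}X\Big|\le4\delta|B_Q| .
\]
\end{lemma}

\begin{proof}
Write $s=s(Q)$. After a translation and a dilation of the independent variable, $B=B_Q$ is the unit ball. Let
\[
H=\big\{x\in\tfrac34B:\ |V_s(x)\cap B|\ge2\gamma|B|\big\}.
\]
For all $x\in\frac34B$ outside a set of measure $2\delta|B|$, at most half of the directions occur in \eqref{eq:s}. For such $x$, at least a quarter of the segments $[x,x+\frac14\xi]$ have mass at most $s$. They fill a set of measure at least $\frac14\,4^{-d}|B|=2\gamma|B|$. Hence $|\frac34B\setminus H|\le2\delta|B|$.

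We claim that for each Borel set $Y\subset H$ with $|Y|\ge2\delta|B|$ there is a $Cs$-rigid set $X\subset B$ with $|X|\ge\gamma|B|$ and $|X\cap Y|\ge c$. The lemma follows by applying the claim repeatedly to the part of $H$ not yet covered.

For $z=(z_0,\dots,z_d)\in B^{d+1}$ let $Y_z=Y\cap\bigcap_iV_s(z_i)$. By the definition of $H$, the mean of $|Y_z|$ over $z$ is at least $(2\gamma)^{d+1}|Y|$. For $c$ small, the tuples with $|\det(z_1-z_0,\dots,z_d-z_0)|<c$ form a fraction at most $\frac12(2\gamma)^{d+1}$ of $B^{d+1}$. We can therefore fix $z$ for which this determinant is at least $c$ in absolute value and $|Y_z|\ge\frac12(2\gamma)^{d+1}|Y|$.

Let $u\in\cU$. For $x\in Y_z$ we have
\begin{equation}\label{eq:anchor}
|(u(x)-u(z_i))\cdot(x-z_i)|\le2s,\qquad i=0,\dots,d .
\end{equation}
Subtracting the expression for $i$ from the one for $0$, we see that on $Y_z$ the function $u(x)\cdot(z_i-z_0)$ is within $4s$ of an affine function of $x$. So there is an affine map $p(x)=Mx+b$ with $|u-p|\le Cs$ on $Y_z$. By \eqref{eq:anchor}, the quadratic polynomial $(p(x)-u(z_0))\cdot(x-z_0)$ is bounded by $Cs$ on $Y_z$. By Lemma \ref{lem:poly}(i) the same holds on $B$. Its leading part is $x\cdot Mx$, so $|\sym M|\le Cs$. Thus $a(x)=p(x)-(\sym M)x$ is a rigid motion with $|u-a|\le Cs$ on $Y_z$.

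It remains to enlarge $Y_z$. Let $X'=\{x'\in B:|Y_z\cap V_s(x')|\ge\gamma|Y_z|\}$. Since $Y_z\subset H$, Fubini's theorem gives
\[
2\gamma|B||Y_z|\le\int_B|Y_z\cap V_s(x')|\,dx'\le|X'||Y_z|+\gamma|B||Y_z| .
\]
Hence $|X'|\ge\gamma|B|$. By Lemma \ref{lem:poly}(ii), $|u-a|\le Cs$ on $X'$. The set $X=Y_z\cup X'$ has the required properties.
\end{proof}

For $X\in\cX(Q)$ and $u\in\cU$ we fix a rigid motion $a^u_X$ with $|u-a^u_X|\le Cs(Q)$ on $X$.

\subsection{Construction of the partition}

\begin{proof}[Proof of Theorem \ref{th:lines}]
By scaling, $Q_0$ is the unit cube; we identify it with $[0,1)^d\in\mathcal D$ where boundaries play no role. It suffices to treat $(\mu,1)$-admissible functions and to obtain the error $C_0=C_0(d)\ge1$ in place of $h$. Indeed, if $u$ is $(\mu,h)$-admissible, then $C_0u/h$ is $(C_0\mu/h,1)$-admissible. In Steps I--IV we treat a finite family $\cU$.

\smallskip
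\textbf{Step I (Cells):} Let $\cS$ be the family from Theorem \ref{th:bad}. We call $T\in\mathcal D\setminus\cS$ a \emph{top} if $T=Q_0$ or if its parent is in $\cS$. The \emph{cell} of $T$ is
\[
\Omega_T=T\setminus\bigcup\{Q\in\cS:Q\subset T\}.
\]
The cells are pairwise disjoint. As $\sum_{\cS}|Q|<\infty$, almost every point lies in only finitely many cubes of $\cS$, and hence in a cell. Each cube of $\cS$ is maximal among the cubes removed from $T$ for at most one top $T$. Consequently,
\begin{equation}\label{eq:cells}
\Hd(\partial^*\Omega_{Q_0}\cap Q_0)+\sum\nolimits_{T\ne Q_0}\big(\Per(\Omega_T)+\Per(T)\big)\le C\|\mu\|,
\end{equation}
where the first term is absent if $Q_0\in\cS$.

\smallskip
\textbf{Step II (Finitely many rigid motions in a cell):} Fix a top $T$, write $\cX(T)=\{X_1,\dots,X_{N_T}\}$, and let $a^u_i=a^u_{X_i}$. We construct a Borel function $i:\Omega_T\to\{1,\dots,N_T\}$ such that, with $M=M(d)$,
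\begin{equation}\label{eq:labels}
|u(x)-a^u_{i(x)}(x)|\le M\qquad\text{for a.e. }x\in\Omega_T\text{ and all }u\in\cU .
\end{equation}

Let $Q'$ be a child of $Q$, both not in $\cS$, and let $X'\in\cX(Q')$. Then $X'\subset\frac34B_Q$ and $|X'|\ge2^{-d}\gamma|B_Q|=8\delta|B_Q|$. By Lemma \ref{lem:ball} we can fix a \emph{predecessor} $X\in\cX(Q)$ with $|X\cap X'|\ge4\delta|B_Q|/N$. Lemma \ref{lem:poly}(i) gives
\begin{equation}\label{eq:step}
\sup\nolimits_{B_Q}|a^u_X-a^u_{X'}|\le C\big(s(Q)+s(Q')\big).
\end{equation}

For $x\in\Omega_T$ let $T=Q^0\supset Q^1\supset\cdots$ be the dyadic cubes containing $x$. None of them is in $\cS$, so $\sum_ks(Q^k)\le\frac12$. Let $X^k$ be the first set of $\cX(Q^k)$, and let $X_{i_k(x)}\in\cX(T)$ be its $k$-fold predecessor. Summing \eqref{eq:step}, we find $|a^u_{X^k}(x)-a^u_{i_k(x)}(x)|\le M$.

Suppose that $u$ is approximately continuous at $x$, and let $\eta>0$. For large $k$ we have $|u-u(x)|\le\eta$ on at least half of $X^k$. By Lemma \ref{lem:poly}(i), $|a^u_{X^k}(x)-u(x)|\le C(\eta+s(Q^k))$. Thus $a^u_{X^k}(x)\to u(x)$, and \eqref{eq:labels} holds with $i(x)=\liminf_ki_k(x)$.

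\smallskip
\textbf{Step III (Splitting a cell):} The level sets of $i$ may be irregular where two of the rigid motions are close to each other. We therefore merge such labels. For a constant $M_1$ to be chosen, define
\[
\rho_{ij}(x)=\max_{u\in\cU}|a^u_i(x)-a^u_j(x)|,\qquad Z_{ij}=\{x\in T:\rho_{ij}(x)\le M_1\}.
\]
The sets $Z_{ij}$ are convex. They cut $T$ into at most $2^{N^2}$ atoms $F$, and each set $W=\Omega_T\cap F$ satisfies
\begin{equation}\label{eq:W}
\Per(W)\le\Per(\Omega_T)+N^2\Per(T).
\end{equation}
Fix $F$. Join two labels $i,j$ if $F\subset Z_{ij}$, and call the connected components of this graph \emph{classes}. For each class $\Gamma$ let
\[
P=\{x\in W:i(x)\in\Gamma\}.
\]
These sets are the pieces of our partition. By \eqref{eq:labels}, on $P$ each $u\in\cU$ is a.e.\ within $M+NM_1$ of a rigid motion. We now estimate $\Per(P)$.

If $i$ and $j$ are in different classes, then $\rho_{ij}\ge M_1$ on $\overline F$. Along a line $L$ with direction $\xi$, the function $(a^u_i-a^u_j)\cdot\xi$ is constant. We call $L$ \emph{separating} if for all $i,j$ in different classes there is $u\in\cU$ for which this constant exceeds $2M+1$ in absolute value. This is an open condition on $L$. For $x\in\overline F$, the directions of the non-separating lines through $x$ have measure at most $CN^2(2M+1)/M_1$. We fix $M_1=M_1(d)$ such that this is at most $\frac12$.

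For a.e.\ line $L$, the set $W\cap L$ is equivalent to a union $W_L$ of $\frac12N_L(W)$ disjoint open intervals. Moreover, \eqref{eq:labels} holds at a.e.\ point of $W\cap L$, and by \eqref{eq:BP} the admissibility condition holds for a.e.\ pair of points of $L$. Suppose that $L$ is also separating. Let $J\subset W_L$ be an open interval with $\mu_L(J)\le\frac12$. For a.e.\ $x,x'\in J$ and all $u\in\cU$ we have $|(u(x)-u(x'))\cdot\xi|\le\frac12$, and so
\[
|(a^u_{i(x)}-a^u_{i(x')})\cdot\xi|\le2M+\tfrac12\quad\text{on }L .
\]
Hence $i(x)$ and $i(x')$ are in the same class, and $\chi_P$ is a.e.\ constant on $J$. Removing at most $2\mu_L(W_L)$ points splits $W_L$ into such intervals. We conclude that
\begin{equation}\label{eq:count}
N_L(P)\le N_L(W)+2\mu_L(W_L)\qquad\text{for a.e. separating }L .
\end{equation}

Each point of $\overline F$ has a neighborhood and an open set of directions for which all lines meeting the neighborhood are separating. By \eqref{eq:count} and Section \ref{sec:cacc}(c), in this neighborhood $D_\xi\chi_P$ is a finite measure for $d$ linearly independent directions $\xi$. As $\overline F$ is compact, $P$ has finite perimeter. Since $\partial^*P\subset\overline F$, we then get
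\[
\int_{\{L\text{ separating}\}}N_L(P)\,dL=\int_{\partial^*P}\int_{\{\xi:\ x+\R\xi\text{ separating}\}}|\nu_P(x)\cdot\xi|\,d\xi\,d\Hd(x)\ge c\Per(P).
\]
Together with \eqref{eq:count}, this yields
\begin{equation}\label{eq:P}
\Per(P)\le C\Per(W)+C\int\mu_L(W_L)\,dL .
\end{equation}

\smallskip
\textbf{Step IV (Summation):} The sets $W$, for all tops and atoms, are pairwise disjoint. So for a.e.\ $L$ the open sets $W_L$ are pairwise disjoint, and $\sum_W\mu_L(W_L)\le\mu_L(L)$. Each $W$ contains at most $N$ pieces. By \eqref{eq:cells}, \eqref{eq:W} and \eqref{eq:P}, the pieces in the cells with $T\ne Q_0$ have total perimeter at most $C\|\mu\|$. The pieces in $\Omega_{Q_0}$ contribute at most $C(1+\|\mu\|)$. This is the desired bound if $\|\mu\|\ge c_0$, for any fixed $c_0=c_0(d)>0$.

If $\|\mu\|<c_0$ and $Q_0$ is a top, we do not split $\Omega_{Q_0}$, and we use \eqref{eq:cells} for its perimeter. We have to check that one rigid motion suffices on this cell. Let $B=B_{Q_0}$. By \eqref{eq:BP}, the pairs in $B\times B$ with $\mu[x,x']>\frac12$ have measure at most $C\|\mu\|$. For $c_0$ small this is at most $\frac14\gamma^2|B|^2$. Then, for each $j$, at least half of the points $x'\in X_j$ satisfy $|X_1\cap V_{1/2}(x')|\ge\frac12|X_1|$. At these points $|u-a^u_1|\le C$ by Lemma \ref{lem:poly}(ii). Hence $|a^u_j-a^u_1|\le C$ on $B$ by Lemma \ref{lem:poly}(i). In view of \eqref{eq:labels}, $|u-a^u_1|\le C$ a.e.\ on $\Omega_{Q_0}$.

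\smallskip
\textbf{Step V (All admissible functions):} Choose a sequence $(u_k)_k$ of admissible functions which is dense among all admissible functions with respect to convergence in measure on $Q_0$. Let $(P^k_j)_j$ be the partition for $\cU=\{u_1,\dots,u_k\}$, ordered by volume. By Section \ref{sec:cacc}(b), a subsequence converges to a partition $(P_j)_j$ with the same perimeter bound.

Given an admissible $u$, choose $v_k\in\{u_1,\dots,u_k\}$ with $v_k\to u$ in measure. There are rigid motions with $|v_k-a^k_j|\le C_0$ a.e.\ on $P^k_j$. If $|P_j|>0$, the maps $a^k_j$ are uniformly bounded on sets whose measure is bounded from below. By Lemma \ref{lem:poly}(i), a subsequence converges to a rigid motion $a_j$. Then $|u-a_j|\le C_0$ a.e.\ on $P_j$.
\end{proof}

\subsection{Proof of Theorems \ref{th:BD} and \ref{th:main}}\label{sec:deduce}

We associate a line weight with any finite measure $\bar\lambda$ on $\R^d$. For a line $L$, restrict $\bar\lambda$ to the tube $\{\dist(\cdot,L)<1/k\}$, project orthogonally onto $L$, and divide by the area of the cross section of the tube. Let $\mu_L$ be the weak$^*$ limit as $k\to\infty$, and put $\mu_L=0$ if there is no limit.

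Fix $\xi$ and $\psi\in C_c(\R)$. By Lebesgue's differentiation theorem, applied to a countable dense set of such functions, the limit exists for a.e.\ $y$. Moreover, $y\mapsto\int\psi\,d\mu_{y+\R\xi}$ is the density of the absolutely continuous part of the projection of $\psi(x\cdot\xi)\bar\lambda$ onto $\xi^\perp$. It follows that $\|\mu\|\le\bar\lambda(\R^d)$. It also follows, for any measurable family $(\nu_y)_y$ of positive measures on the lines $y+\R\xi$, that
\begin{equation}\label{eq:dominate}
\int_{\xi^\perp}\nu_y\,dy\le\bar\lambda\quad\Longrightarrow\quad\nu_y\le\mu_{y+\R\xi}\ \text{ for a.e. }y .
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:main}]
Take $\bar\lambda=\lambda+h\Hd\llcorner\partial\Omega$, and extend $u\in\cK(\lambda,h)$ by zero. For Borel sets $B\subset\partial\Omega$ we have $\int\#(B\cap(y+\R\xi))\,dy\le\Hd(B)$. By \eqref{eq:dominate}, for a.e.\ line the measure $\mu_L$ dominates $|Du^\xi_y|_h$ on $\Omega\cap L$ and gives mass at least $h$ to each point of $\partial\Omega\cap L$. A segment of such a line with mass less than $h$ therefore lies outside $\Omega$, or lies in $\Omega$ and contains no jump of size $h$ or more. In the latter case $|Du^\xi_y|=|Du^\xi_y|_h$ on the segment. By \eqref{eq:BP}, $u$ is $(\mu,h)$-admissible. We apply Theorem \ref{th:lines} in a cube containing $\Omega$ and intersect the pieces with $\Omega$.
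\end{proof}

\begin{proof}[Proof of Theorem \ref{th:BD}]
We use the Poincar\'e and trace inequalities in $BD$ \cite[Chapter II]{Temam}. After subtracting a rigid motion, the extension $\bar u$ of $u$ by zero satisfies $|E\bar u|(\R^d)\le C(\Omega)|Eu|(\Omega)$. Take $\bar\lambda=|E\bar u|$. By slicing \cite[Proposition 3.2]{ACD} and \eqref{eq:dominate}, $\bar u$ is $(\mu,h)$-admissible, and Theorem \ref{th:lines} applies.
\end{proof}

\section{Proof of further results}\label{sec:further}

\subsection{Structure of GBD functions}

\begin{proof}[Proof of Corollary \ref{cor:fine}]
(i) Let $a=\sum_ja_j\chi_{P_j}$ and let $\Sigma$ be the interface. For each $\xi$ and a.e.\ $y$, the slice $a^\xi_y$ is a step function with jumps in the finite set $\Sigma^\xi_y$. Since $|v|\le h$, we have
\[
|Dv^\xi_y|\le2|Du^\xi_y|_h+2h\,\mathcal H^0\llcorner\Sigma^\xi_y .
\]
We integrate in $y$ and apply \cite[Proposition 3.2]{ACD}.

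(ii) Theorem \ref{th:main} gives piecewise rigid motions $a^k$ with $\|u-a^k\|_\infty\le1/k$. By Section \ref{sec:cacc}(a), for $\Hd$-a.e.\ $x$ and all $k$ the blow-ups of $a^k$ at $x$ converge in measure to a function $g_k$ which is constant on two complementary half balls. The sequence $(g_k)_k$ is Cauchy in $L^\infty$. Its limit is of the same form, and it is the limit in measure of the blow-ups of $u$.

If $u\in BD(\Omega)$, then $r^{1-d}|Eu|(B_r(x))$ stays bounded as $r\to0$ for $\Hd$-a.e.\ $x$, see \cite[Theorem 2.56]{AFP}. By the Sobolev-Poincar\'e inequality in $BD$ \cite{Temam}, the blow-ups are bounded in $L^{d/(d-1)}$ up to rigid motions. These are bounded by Lemma \ref{lem:poly}(i), because the blow-ups converge in measure. So the blow-ups are equiintegrable and converge in $L^1$.
\end{proof}

\subsection{The asymptotic coarea formula}

\begin{proof}[Proof of Theorem \ref{th:formula}]
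(i) The upper bound follows from Theorem \ref{th:main} and \eqref{eq:lambda}, since $\int_{J_u}\min\{|[u]|,h\}\,d\Hd\to0$.

For the lower bound, take any competitor for $\Theta_h(u;\Omega)$, with interface $\Sigma_h$ and remainder $v_h=u-\sum_ja_j\chi_{P_j}$. As in the previous proof, $v_h\in BD(\Omega)$. The slices of $v_h$ and $u$ have the same diffuse derivative, so $E^dv_h=E^du$ by \cite[Theorem 4.5]{ACD}. Off $\Sigma_h$ we have $[v_h]=[u]$ up to an $\Hd$-null set, and $|[v_h]|\le2h$. Thus the jump part satisfies
\[
|E^jv_h|_*(\Omega)\le2h\,\Hd(\Sigma_h)+\int_{J_u}\min\{|[u]|,2h\}\,d\Hd .
\]
Since $v_h\to0$ uniformly, $E^jv_h\to-E^du$ in the sense of distributions. Lower semicontinuity and Section \ref{sec:cacc}(a) give the claim.

(ii) Passing to common refinements, we see that
\begin{equation}\label{eq:subadd}
\Theta_h(u+v;\Omega)\le\Theta_{(1-\theta)h}(u;\Omega)+\Theta_{\theta h}(v;\Omega),\qquad0<\theta<1 .
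\end{equation}
For symmetric $M$, the set function $p(U)=\Theta_1(Mx;U)$ is monotone, translation invariant, and superadditive on disjoint open sets. It satisfies $h\Theta_h(Mx;U)=h^dp(U/h)$. Therefore the limit
\[
\phi(M)=\lim_{R\to\infty}R^{-d}p\big((0,R)^d\big)
\]
exists, and $h\Theta_h(Mx;U)\to\phi(M)|U|$ for each cube $U$ parallel to the axes. By (i), $|M|_*\le\phi(M)\le C|M|$. By \eqref{eq:subadd}, $\phi(M)\le(1-\theta)^{-1}\phi(M')+C\theta^{-1}|M-M'|$, so $\phi$ is continuous. If $M=z\odot\nu\neq0$, then $Mx$ differs from $z(\nu\cdot x)$ by a rigid motion. Slabs orthogonal to $\nu$ of width $2h/(|z||\nu|)$ show that $\phi(M)\le|z||\nu|=|M|_*$.

Let $v=\sum_i\chi_{U_i}M_ix$ with finitely many disjoint cubes $U_i\subset\Omega$. Then $\Theta_h(v;\Omega)$ differs from $\sum_i\Theta_h(M_ix;U_i)$ by at most $2\sum_i\Hd(\partial U_i)$. So the formula holds for $v$. For $u\in SBD(\Omega)$ we can choose $v$ such that $\eta=\|e(u)-e(v)\|_{L^1}$ is arbitrarily small. Using \eqref{eq:subadd} and applying (i) to $u-v$, we get
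\[
(1-\theta)\Big(\int_\Omega\phi(e(v))-\frac{C\eta}\theta\Big)\le\liminf_{h\to0}h\Theta_h(u;\Omega)\le\limsup_{h\to0}h\Theta_h(u;\Omega)\le\frac{\int_\Omega\phi(e(v))}{1-\theta}+\frac{C\eta}\theta .
\]
We let first $\eta\to0$ and then $\theta\to0$.

(iii) One implication is contained in (i). Conversely, let $h_k\to0$ and let $\Sigma_k$ be interfaces of competitors with $2h_k\Hd(\Sigma_k)\le K$. Fix $\xi$, and let $N_k(y)=\#(\Sigma_k)^\xi_y$. For a.e.\ $y$, the continuous function $u^\xi_y$ is within $h_k$ of a step function with at most $N_k(y)$ jumps. The sum of the absolute values of its increments over $q$ nonoverlapping intervals in $\Omega^\xi_y$ is thus at most $2h_k(N_k(y)+q)$. Hence its variation is at most $\liminf_k2h_kN_k(y)$. By Fatou's lemma, the integral of the variation over $y$ is at most $K$. So $u\in BD(\Omega)$ by \cite[Proposition 3.2]{ACD}.
\end{proof}

\subsection{Finite elasticity}

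The reduction to the linear strain follows an idea of Kohn \cite{Kohn}. We use two results of \cite{FJM} on a bounded Lipschitz domain. The first is the rigidity estimate \cite[Theorem 3.1]{FJM}: $\min_{R\in SO(d)}\|\nabla v-R\|_{L^2}\le C\|\dist(\nabla v,SO(d))\|_{L^2}$. The second is Lipschitz truncation \cite[Proposition A.1]{FJM}: for $w\in W^{1,1}$ and $t>0$ there is $v$ with $\|\nabla v\|_\infty\le Ct$ and $\|\nabla v-\nabla w\|_{L^1}\le C\int_{\{|\nabla w|>t\}}|\nabla w|$. Constants may now depend on $\Omega$.

\begin{proof}[Proof of Theorem \ref{th:nonlinear}]
Let $\varepsilon=\int_\Omega\dist(\nabla w,SO(d))\,dx$ and $g(F)=\sqrt{1+|F|^2}-1$. The function $g$ is convex and $1$-Lipschitz, and it is comparable to $\min\{|F|^2,|F|\}$. Taylor expansion shows that
\begin{equation}\label{eq:taylor}
\big|\dist(I+F,SO(d))-|\sym F|\big|\le Cg(F).
\end{equation}
Truncation with $t=2\sqrt d$ gives $v$ with $\|\nabla v\|_\infty\le C$ and $\|\nabla v-\nabla w\|_{L^1}\le C\varepsilon$. Then $\int\dist^2(\nabla v,SO(d))\le C\varepsilon$, and so $\int|\nabla v-R|^2\le C\varepsilon$ for some rotation $R$. Replacing $w$ by $R^Tw$, we may assume that $R=I$. By \eqref{eq:taylor}, the displacement $u=w-{\rm id}$ satisfies
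\[
\int_\Omega g(\nabla u)\,dx+\int_\Omega|e(u)|\,dx\le C\varepsilon .
\]
Theorem \ref{th:BD} with $h/2$ gives pieces $P_j$, which we may assume to have positive measure, and rigid motions $a_j(x)=A_jx+b_j$. Including the part on $\partial\Omega$, we have $\sum_j\Per(P_j)\le C(1+\varepsilon/h)$.

Extend $u-a_j$ to a function in $W^{1,1}(\R^d;\R^d)$ and truncate its components at $\pm h$. This does not change the gradient on $P_j$. By mollification and the Gauss-Green formula, $|\int_{P_j}(\nabla u-A_j)\,dx|\le Ch\Per(P_j)$. Jensen's inequality then yields
\[
\sum\nolimits_j|P_j|\,g(A_j)\le\int_\Omega g(\nabla u)\,dx+Ch\sum\nolimits_j\Per(P_j)\le C(\varepsilon+h).
\]
By \eqref{eq:taylor} there are rotations $R_j$ with $\rho_j:=|I+A_j-R_j|\le Cg(A_j)$. If $\rho_j>0$, we cut $P_j$ by a cubic grid of mesh $h/(2\sqrt d\,\rho_j)$. For a suitable translate of the grid, this adds perimeter at most $C|P_j|\rho_j/h$. The total added perimeter is therefore at most $C(1+\varepsilon/h)$. On each new piece, $(I+A_j-R_j)x$ is within $h/2$ of a constant. Hence $w$ is within $h$ of a map $R_jx+b$.
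\end{proof}

\end{document}
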